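\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\def\<{\langle}
\def\>{\rangle}
\def\R{\mathbb R}
\def\S{\mathbb S}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\eps{\varepsilon}
\def\de{\,{\rm d}}
\def\sT{{\sf T}}
\def\cL{\mathcal L}
\def\cK{\mathcal K}
\def\cZ{\mathcal Z}
\def\alg{{\rm alg}}
\def\RS{{\rm RS}}
\def\SGD{{\rm SGD}}
\def\normal{{\sf N}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}

\title{Solving Systems of Random Equations via Stochastic\\ Gradient Descent: The Sharp Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
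\maketitle

\begin{abstract}
Consider $n\approx\alpha d$ independent, rotationally invariant Gaussian polynomial equations on the unit sphere of $\R^d$. Montanari and Subag designed an algorithm, based on spin glass theory, that finds near-solutions up to an explicit threshold $\alpha_\alg$. They observed numerically that stochastic gradient descent (SGD) does almost as well, and left the explanation as an open problem.

We prove that SGD attains this threshold exactly, for every polynomial covariance, if the norm of the iterate is raised linearly from zero to one during the run. The algorithm samples one equation per step, uses no added noise, and runs for a number of epochs independent of $d$. Above the threshold it attains the optimal residual. When each polynomial is a constant plus a homogeneous term, we also show that SGD at fixed norm, from an arbitrary initialization, needs at most one more unknown per equation than the optimal algorithm.

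Optimality holds among all first and second-order methods. No algorithm that evaluates $cd^2$ gradients or $cd$ Hessians improves on SGD, however it chooses its queries and however much it computes.
\end{abstract}

\tableofcontents

\section{Introduction}

Fitting a model with $d$ parameters to $n$ data points amounts to finding a common zero of $n$ functions $F_1,\dots,F_n$ on $\R^d$, or to minimizing the energy
\[
H(x)=\frac12\sum_{i=1}^nF_i(x)^2 .
\]
The standard method is stochastic gradient descent (SGD), which repeatedly picks an index $i$ and takes a short step against the gradient of $F_i^2/2$. The energy is typically non-convex. How many parameters per equation does SGD need, and could a more sophisticated method manage with fewer?

Montanari and Subag \cite{MS23} studied these questions in the following model.

\paragraph{Gaussian equations (GE) model.} Fix a polynomial $\xi(t)=\sum_{k=0}^p\xi_kt^k$ of degree $p\ge2$, with non-negative coefficients and $\xi_0>0$. For $i\le n$ let
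\begin{equation}\label{eq:model}
F_i(x)=\sum_{k=0}^p\sqrt{\xi_k}\sum_{j_1,\dots,j_k=1}^dG^{(k)}_{i,j_1\dots j_k}x_{j_1}\cdots x_{j_k},
\end{equation}
where all entries of $G=(G^{(k)})_{k\le p}$ are independent standard Gaussians. Thus $\E F_i(x)F_i(y)=\xi(\<x,y\>)$. The unknown ranges over the unit sphere $\S^{d-1}$, and $n,d\to\infty$ with $n/d\to\alpha\in(0,1]$. A near-solution is a point where $H(x)/n$ is small.

\medskip
The main result of \cite{MS23} is an algorithm, combining approximate message passing with Hessian descent, that reaches an explicit energy $n\,u_\alg(\alpha,\xi)$. This energy vanishes below a threshold $\alpha_\alg(\xi)$. The companion paper \cite{MS26} shows that no algorithm with Lipschitz dependence on $G$ does better. For some $\xi$, solutions exist well beyond $\alpha_\alg$.

Much less was known about SGD. The guarantee for gradient descent in \cite[Appendix D]{MS23} comes from linearizing around the initialization. It misses $\alpha_\alg$ by a factor that can grow with the degree. Yet the simulations in \cite{MS23} put the energy of SGD very close to $u_\alg$, and that paper singles out a proof of this near-optimality as a major open problem.

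\subsection{Summary of contributions}

\begin{itemize}
\item \emph{SGD attains the algorithmic threshold.} Run SGD for $E$ epochs with stepsize proportional to $E^{-1/2}$, and let the norm of the iterate grow linearly from $0$ to $1$. We call this \emph{norm warm-up}. For every $\xi$, the final energy converges to $u_\alg$ as $d\to\infty$ and then $E\to\infty$ (Theorem \ref{thm:main}). Nothing in the algorithm is tuned to $\xi$ or $\alpha$.

\item \emph{Near-optimality without warm-up.} Suppose $\xi(t)=\xi_0+\xi_pt^p$, the form used in the experiments of \cite[Section 5]{MS23}. Then SGD on the unit sphere finds near-solutions from any starting point as soon as $1/\alpha\ge1/\alpha_\alg+1$ (Theorem \ref{thm:plain}).

\item \emph{No first or second-order method does better.} Going below $u_\alg$ requires $\Omega(d^3)$ adaptive linear measurements of $G$, hence $\Omega(d^2)$ gradients or $\Omega(d)$ Hessians (Theorem \ref{thm:lower}). No stability of the algorithm is assumed. In particular, no other choice of stepsizes, batches or momentum takes SGD past $\alpha_\alg$ within $o(d^2)$ iterations.
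\end{itemize}

The reason behind the first result is simple. At an approximate local minimum on a sphere, the Lagrange multiplier has to offset the negative curvature of $H$. This multiplier is also the rate at which the energy drops when the sphere is enlarged. An algorithm that stays near local minima of a slowly growing sphere therefore descends at least as fast as Hessian descent. The work lies in showing that the sampling noise alone keeps SGD away from saddles, and in handling small radii, where Hessian descent is not optimal.

\subsection{Organization of the paper}

Section \ref{sec:related} discusses earlier work. The results are stated in Sections \ref{sec:resI} (SGD) and \ref{sec:resII} (the converse), and proved in Sections \ref{sec:sgd} and \ref{sec:lower}. Section \ref{sec:conclusion} lists open problems. Two deterministic lemmas are proved in the appendices.

\subsection{Definitions and notations}

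We write $|\cdot|$ for the Euclidean norm and $P_U$ for the orthogonal projector onto $U$. The abbreviation `whp' means with probability tending to one. Constants $C,c>0$ depend only on $\xi$, $\alpha$ and their subscripts. We use the normalization
\[
f=F/\sqrt n,\qquad h=H/n=|f|^2/2 .
\]
The array $G$ is a standard Gaussian vector in $\cK=\bigoplus_{k\le p}\R^n\otimes(\R^d)^{\otimes k}$. Let $\|G\|_*$ be the maximum of $\<G^{(k)},v_0\otimes\dots\otimes v_k\>$ over $k\le p$ and unit vectors $v_i$. The usual net argument gives
\begin{equation}\label{eq:inj}
\|G\|_*\le C\sqrt d\quad\text{with probability at least }1-e^{-d},
\end{equation}
and shows that $\|G\|_*/\sqrt d$ has bounded moments. On this event, $f$ and all its derivatives are bounded in operator norm by constants on bounded sets. We use these bounds freely.

\section{Further related work}\label{sec:related}

\paragraph{Optimization in machine learning.} Neural tangent theory \cite{JGH18,COB19} proves convergence when the iterates stay close to the initialization. Noisy gradient methods escape strict saddles \cite{GHJY15}. So does SGD, under the assumption that its noise is correlated with the directions of negative curvature \cite{DKLH18}. Proposition \ref{prop:noise} proves such a property for the GE model. Treating the norm and the direction of the weights separately is the idea of weight normalization \cite{SK16}.

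\paragraph{Statistical physics.} The GE model has been studied by the replica method \cite{Urb23} and by dynamical mean field theory \cite{KU23}. Montanari and Urbani \cite{MU25} used the latter for two-layer networks, and found that the scale of the weights grows on a slower time scale than the other variables. These analyses are not rigorous.

\paragraph{Spin glass theory.} Hessian descent, and the uniform control of the Hessian spectrum on which it rests, are due to Subag \cite{Sub21}. The closest precedent for our analysis of SGD is Sellke's theorem \cite{Sel24} that low temperature Langevin dynamics reaches the threshold energy of a pure spherical spin glass. He shows that approximate local optima have at least that energy, by homogeneity, and Theorem \ref{thm:plain}(a) follows this plan. Theorem \ref{thm:main} needs neither homogeneity nor isotropic noise. Proposition \ref{prop:RS} is a topological trivialization result in the spirit of \cite{Fyo15,BCNS22}. Its treatment of approximate critical points parallels \cite{HS23b}.

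\paragraph{Hardness.} The lower bound of \cite{MS26} uses the branching overlap gap property of Huang and Sellke \cite{HS21,HS23a}; see also \cite{HSS26}. That method requires overlaps between outputs on correlated inputs to concentrate. We keep its picture of an output built from orthogonal increments, but must allow macroscopic increments. Our setting is the oracle model of \cite{NY83}, in which lower bounds for random quadratic problems were proved in \cite{SER18,BHSW20}. The proof uses the F\"ollmer drift \cite{Fol85,Leh13}, Gordon's inequality \cite{Gor85}, energy increment arguments as in \cite{FK99}, and the Gaussian smoothing of tensors of Lata\l a \cite{Lat06} (see also \cite{Ade25}).

\section{Rigorous results (I): Stochastic gradient descent}\label{sec:resI}

\subsection{The threshold energy}

For $q\in[0,1]$ and $u\ge0$ define
\begin{equation}\label{eq:Phi}
Q(s;q,u)=\frac{\xi'(q)}{1+\xi'(q)s}-\frac1{\alpha s}-2u\,\xi''(q)s,\qquad
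\Phi(q,u)=\frac12\sup_{s>0}Q(s;q,u).
\end{equation}
The function $\Phi$ is continuous, and non-increasing in $u$. The first term of $Q$ lies in $[0,1/s]$, so
\begin{equation}\label{eq:Phibounds}
\sqrt{2u\,\xi''(q)(1/\alpha-1)}\le-\Phi(q,u)\le\sqrt{2u\,\xi''(q)/\alpha}.
\end{equation}
Let $q_\RS$ be the minimizer of the convex function $\xi(q)\xi'(q)/q$ on $[0,\infty)$. It is zero exactly when $\xi'(0)=0$. Put $q_*=q_\RS\wedge1$ and
\[
u_\RS(q)=\frac12\Big(\sqrt{\xi(q)}-\sqrt{q\xi'(q)/\alpha}\Big)_+^2 .
\]
Define the continuous function $u:[0,1]\to[0,\infty)$ by
\begin{equation}\label{eq:ODE}
u=u_\RS\ \text{ on }[0,q_*],\qquad u'(q)=\Phi(q,u(q))\ \text{ on }[q_*,1].
\end{equation}
Then $u_\alg=u(1)$ and $\alpha_\alg=\sup\{\alpha\le1:u_\alg=0\}$. These are the definitions of \cite[Section 4.1]{MS23} in different notation. Note that $u_\alg$ is non-decreasing in $\alpha$.

\subsection{Description of the algorithm}

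Fix a number of epochs $E$ and set $\eta=E^{-1/2}$. Start from $\theta^0\in\S^{d-1}$. For $k=0,\dots,En-1$, draw $i_k$ uniformly from $\{1,\dots,n\}$, independently of everything else, and set
\begin{equation}\label{eq:SGD}
v^k=\frac\eta n\,\nabla_\theta\Big[\frac12F_{i_k}(r_k\theta)^2\Big]_{\theta=\theta^k},\qquad
\theta^{k+1}=\frac{\theta^k-v^k}{|\theta^k-v^k|}.
\end{equation}
The output is $x^\SGD=\theta^{En}$. \emph{SGD with norm warm-up} is the choice $r_k=k/(En)$. \emph{Plain SGD} is the choice $r_k=1$.

\subsection{Achievable energy}

\begin{theorem}\label{thm:main}
For every $\xi$ and $\alpha\in(0,1]$, SGD with norm warm-up, started independently of $G$, satisfies
\[
\lim_{E\to\infty}\ \limsup_{n,d\to\infty}\ \E\Big|\frac1nH(x^\SGD)-u_\alg(\alpha,\xi)\Big|=0 .
\]
In particular, it finds near-solutions if $\alpha<\alpha_\alg$ and does not if $\alpha>\alpha_\alg$.
\end{theorem}

\begin{theorem}\label{thm:plain}
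Run plain SGD from any initialization, possibly dependent on $G$. Then
\[
\lim_{E\to\infty}\limsup_{n,d\to\infty}\E\Big(\frac1nH(x^\SGD)-\bar u\Big)_+=0
\]
in each of the following cases.
\begin{enumerate}
\item[(a)] $\xi(t)=\xi_0+\xi_pt^p$ and $\bar u=\frac12\big(\sqrt{\xi_0}-I\sqrt{1/\alpha-1}\big)_+^2$, where $I=\int_0^1\sqrt{\xi''(q)}\de q$.
\item[(b)] $q_\RS>1$ and $\bar u=u_\alg$.
\end{enumerate}
\end{theorem}

In case (a), Eqs.~\eqref{eq:Phibounds} and \eqref{eq:ODE} give $u_\alg\ge\frac12(\sqrt{\xi_0}-I\sqrt{1/\alpha})_+^2$, and so $\alpha_\alg\le I^2/\xi_0$. This yields the following.

\begin{corollary}
If $\xi(t)=\xi_0+\xi_pt^p$, plain SGD finds near-solutions whenever $1/\alpha\ge1+1/\alpha_\alg$.
\end{corollary}

For the example $\xi(t)=1+t^3/16$ of \cite{MS23}, where $\alpha_\alg\approx0.16$, Theorem \ref{thm:plain} covers $\alpha\le1/7\approx0.143$. The ratio between our guarantee and $\alpha_\alg$ is always at least $1/2$. It tends to one as $\alpha_\alg\to0$, uniformly in the degree.

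\begin{remark}
The simulations of \cite{MS23} use a non-Gaussian model with the same covariance, reshuffled minibatches, and projection onto the unit ball. Our theorems concern the iteration \eqref{eq:SGD} in the Gaussian model. We do not claim that plain SGD is exactly optimal in general.
\end{remark}

\section{Rigorous results (II): Optimality among first and second-order methods}\label{sec:resII}

An \emph{algorithm with $t$ measurements} chooses vectors $w_1,\dots,w_t\in\cK$ one at a time, observes each $\<G,w_s\>$ exactly, and outputs $x^\alg\in\S^{d-1}$. Every choice is an arbitrary measurable function of the earlier answers and of an independent random seed.

\begin{theorem}\label{thm:lower}
For every $\xi$, $\alpha\in(0,1]$ and $\eps>0$ there exists $c>0$ such that, for all large $d$, every algorithm with at most $cd^3$ measurements satisfies
\[
\P\Big(\frac1nH(x^\alg)\le u_\alg(\alpha,\xi)-\eps\Big)\le e^{-cd}.
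\]
\end{theorem}

The vector $F(x)$ consists of $n$ measurements. Once it is known, $\nabla H(x)=\sum_iF_i(x)\nabla F_i(x)$, or any minibatch version of it, costs $d$ more. The Hessian $\sum_i(\nabla F_i\nabla F_i^\sT+F_i\nabla^2F_i)$ costs at most $nd+d^2$ more.

\begin{corollary}
After decreasing $c$, the bound of Theorem \ref{thm:lower} holds for every algorithm that accesses the problem through at most $cd^2$ values, gradients or stochastic gradients of $H$, and at most $cd$ Hessians.
\end{corollary}

Some polynomial limit on the number of queries is unavoidable, since $O(d^{p+1})$ measurements reveal $G$.

\section{Analysis of stochastic gradient descent}\label{sec:sgd}

For a point $x$ with $q=|x|^2\in(0,1]$, let $P$ project onto $x^\perp$ and define
\begin{gather*}
g=P\nabla h(x),\qquad z=-\<x,\nabla h(x)\>/q,\qquad K=P\nabla^2h(x)P,\qquad M=K+zP,\\
b_i=P\nabla f_i(x),\qquad \Sigma=\sum_{i=1}^nf_i(x)^2\,b_ib_i^\sT .
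\end{gather*}
We regard these matrices as acting on $x^\perp$. Here $g$ and $M$ are the Riemannian gradient and Hessian on the sphere through $x$, and $\Sigma$ describes the sampling noise. Under a radial move, the derivative of $h$ with respect to $q$ is $-z/2$.

We will see that the bulk spectrum of $K$ starts at $2\Phi(q,h(x))$. Accordingly, we call $x$ a \emph{$\gamma$-minimum} if
\begin{equation}\label{eq:gmin}
|g|\le\gamma\qquad\text{and}\qquad z+2\Phi(q,h(x))\ge-\gamma .
\end{equation}
The second condition is the differential inequality that corresponds to \eqref{eq:ODE}. The proofs rest on three propositions. The first says that the noise excites the unstable directions at every saddle of positive energy. The second says that there are no spurious minima at small radius. The third describes a short stretch of SGD.

\begin{proposition}\label{prop:noise}
For all $\eps,\gamma>0$ there exists $\gamma'\in(0,\gamma]$ such that the following holds whp. Every $x$ with $q\in[\eps,1]$, $h(x)\ge\eps$ and $|g|\le\gamma'$ either is a $\gamma$-minimum or satisfies $\Tr({\bf 1}\{M\le-\gamma/2\}\Sigma)\ge\gamma'$.
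\end{proposition}

\begin{proposition}\label{prop:RS}
For all $\eps>0$ there exists $\gamma\in(0,\eps]$ such that, whp, every $\gamma$-minimum with $\eps\le q\le1\wedge(q_\RS-\eps)$ satisfies $h(x)\le u_\RS(q)+\eps$.
\end{proposition}

\begin{proposition}\label{prop:window}
Fix $G$ satisfying \eqref{eq:inj}, let $T\ge1$, and let $\eta$ be small enough depending on $T$. Run $N=Tn/\eta$ steps of either version of \eqref{eq:SGD}, from direction $\theta$ and radius $r$, and call the resulting direction $\theta'$. Let $\hat g=rg$, $\hat M=r^2M$, $\hat\Sigma=r^2\Sigma$, evaluated at $r\theta$ (all zero if $r=0$). Then $D=h(r\theta')-h(r\theta)$ satisfies
\begin{gather}
\E D\le C\eta-c|\hat g|^2-\frac\eta4\Tr\big(e^{-2T\hat M}\hat\Sigma\big),\label{eq:drift}\\
\Var(D)\le C_T\,\eta\,(|\hat g|^2+\eta),\qquad \E|\theta'-\theta|^2\le C_T(|\hat g|^2+\eta).\label{eq:var}
\end{gather}
The constants $C,c$ do not depend on $T$.
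\end{proposition}

\subsection{Random matrix theory estimates}

Fix $x$ and abbreviate $\xi'=\xi'(q)$, $\xi''=\xi''(q)$. By \cite[Lemma 7.1]{MS23}, conditionally on $f(x)$ with $h(x)=u$, we have $K=B^\sT B+A$. Here $B$ has rows $b_i$ and independent $\normal(0,\xi'/n)$ entries, and $A$ is an independent GOE matrix with off-diagonal variance $2u\xi''/n$.

Let $q,u>0$. By \cite[Lemma 7.3]{MS23}, the empirical spectral distribution of $K$ converges to a law $\mu_{q,u}$ whose support has minimum $2\Phi(q,u)$. Moreover,
\begin{equation}\label{eq:stieltjes}
s(\lambda)=\frac1\alpha\int\frac{\mu_{q,u}({\rm d}t)}{t-\lambda}\qquad\text{solves}\qquad Q(s(\lambda);q,u)=\lambda .
\end{equation}
This law is a free convolution with a semicircle, so it has a density \cite{Bia97}.

By the Sherman--Morrison formula, $\<b_i,(K-\lambda)^{-1}b_i\>\to\xi's(\lambda)/(1+\xi's(\lambda))$ for non-real $\lambda$. Let $\tilde\mu_{q,u}$ be the measure with this Stieltjes transform. We claim that
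\begin{equation}\label{eq:edge}
\tilde\mu_{q,u}\big((-\infty,2\Phi(q,u)+t)\big)>0\qquad\text{for all }t>0 .
\end{equation}
Otherwise $\xi's/(1+\xi's)$ would extend analytically across this interval, with real values. Then $s$ would extend meromorphically with real values, and $\mu_{q,u}$ would be purely atomic on the interval. This is impossible, since $\mu_{q,u}$ has a density and charges the interval.

\begin{lemma}\label{lem:uniform}
Fix $\eps>0$ and a continuous $\varphi:\R\to\R$. Uniformly over $x$ with $q\in[\eps,1]$, $h(x)\ge\eps$, and over $\mathcal I\subseteq\{1,\dots,n\}$,
\[
\frac1d\Tr\varphi(K)=\int\varphi\de\mu_{q,h(x)}+o_P(1),\qquad
\frac1n\sum_{i\in\mathcal I}\<b_i,\varphi(K)b_i\>=\frac{|\mathcal I|}n\int\varphi\de\tilde\mu_{q,h(x)}+o_P(1).
\]
\end{lemma}

\begin{proof}
On the event \eqref{eq:inj} all the matrices are bounded, so we may assume that $\varphi$ is a polynomial. Fix $x$ and $\mathcal I$, and condition on $f(x)$. Both left-hand sides are $C_\varphi/d$-Lipschitz functions of the standard Gaussian variables defining $A$ and $B$, on the set where these matrices are bounded. Extend them with the same Lipschitz constant and apply Gaussian concentration. On that set, a deviation of fixed size $t$ then has probability at most $2e^{-c_\varphi t^2d^2}$. The means have the stated limits because the rows of $B$ are exchangeable. This convergence is uniform, since the moments are polynomials in $\xi'$ and $u\xi''$. Take a union bound over the $2^n$ sets $\mathcal I$ and over a $1/d$-net of points $x$, and conclude by Lipschitz continuity in $x$.
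\end{proof}

\subsection{Proof of Proposition \ref{prop:noise}}

The noise could degenerate if the residual were carried by a few equations. We first exclude this. We claim that for small enough $\beta>0$, whp there is no pair $(x,\mathcal I)$ with
\[
q\in[\eps,1],\qquad h(x)\ge\eps,\qquad |g|\le\beta,\qquad|\mathcal I|=\lceil n/2\rceil,\qquad\sum_{i\in\mathcal I}f_i(x)^2\le\beta^2 .
\]
Given such a pair, some point in a $\beta$-net of the unit ball satisfies the same conditions with $\eps/2$ and $C_\eps\beta$ in place of $\eps$ and $\beta$. At a fixed point the $f_i$ are independent $\normal(0,\xi(q)/n)$. Given them, $g$ has independent $\normal(0,2h\xi'/n)$ coordinates. The probability that the pair exists is therefore at most
\[
e^{-d}+(3/\beta)^d\,2^n\,(C_\eps\beta)^{n/2}\,(C_\eps\beta)^{d-1},
\]
which tends to zero for small $\beta$. This proves the claim. We may take $\beta\le\gamma$.

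Now let $x$ be as in the statement, with $|g|\le\beta$, and suppose it is not a $\gamma$-minimum. By the claim, $f_i(x)^2\ge\beta^2/n$ on a set $\mathcal I$ of at least $n/2$ indices. Also $z<-2\Phi-\gamma$, where $\Phi=\Phi(q,h(x))$. Hence
\[
\Tr\big({\bf 1}\{M\le-\gamma/2\}\Sigma\big)\ge\frac{\beta^2}n\sum_{i\in\mathcal I}\<b_i,{\bf 1}\{K\le2\Phi+\gamma/2\}\,b_i\>.
\]
Bound the indicator below by $\varphi(K-2\Phi)$, where $\varphi\ge0$ is continuous and equals one on $(-\infty,\gamma/4]$. Lemma \ref{lem:uniform} applies uniformly to this compact family of translates. The limiting integral is positive by \eqref{eq:edge}, and it is continuous in $(q,u)$, which ranges over a compact set. So the right-hand side is bounded below by a positive constant. Let $\gamma'$ be the smaller of this constant and $\beta$.\qed

\subsection{Proof of Proposition \ref{prop:RS}}

Consider the compact set of triples $(q,u,z)$ with $q$ in the stated range, $u\ge u_\RS(q)+\eps$, $z+2\Phi(q,u)\ge0$ and $u,|z|\le C_\eps$. For each triple we will find $\omega>0$ such that, whp, no $x$ with $|x|^2=q$ satisfies
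\begin{equation}\label{eq:excluded}
|g(x)|\vee|h(x)-u|\vee|z(x)-z|\le\omega^2 .
\end{equation}
By rescaling $x$, this also excludes nearby radii, with a smaller tolerance. A finite cover of the compact set then gives the proposition.

\paragraph{A first moment bound.} Fix $\beta>0$, and let $\omega$ be much smaller than $\beta^3$. Let $\Omega$ be the set of points of the sphere where $|g|\le(1+\beta)\omega$ and where $h(\cdot),z(\cdot)$ are within $\beta$ of $u,z$. Suppose $x$ satisfies \eqref{eq:excluded}. By Taylor expansion, $\Omega$ contains $\sqrt{1-|y|^2/q}\,x+y$ for every $y\perp x$ with $\<y,(M^2+\beta^2)y\>\le\omega^2$. Writing $v_{d-1}$ for the volume of the unit ball of $\R^{d-1}$, we get
\[
{\rm Area}(\Omega)\ge v_{d-1}\,\omega^{d-1}\det(M^2+\beta^2)^{-1/2}.
\]
The determinant is controlled by Lemma \ref{lem:uniform}.

Next we bound the expected area. Put $R=\sqrt{2u}$ and $\sigma=\xi'/q+\xi''-\xi'^2/\xi>0$, with all functions evaluated at $q$. At a fixed point, $n|f|^2/\xi$ is chi-square with $n$ degrees of freedom. Given $f$ with $|f|=R$, the variable $z(\cdot)/R$ is $\normal(-\xi'R/\xi,\sigma/n)$. The vector $g$ is independent of it, with density at most $(2\pi R^2\xi'/n)^{-(d-1)/2}$. The sphere has area $(2\pi eq/d)^{d/2}e^{o(d)}$. By Markov's inequality, a point satisfying \eqref{eq:excluded} exists with probability at most $\exp\{d(\Xi+o_\beta(1))\}+o(1)$, where
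\[
\Xi=\frac12\log\frac{e\alpha q}{R^2\xi'}+\frac\alpha2\Big(\log\frac{R^2}\xi+1-\frac{R^2}\xi\Big)-\frac\alpha{2\sigma}\Big(\frac zR+\frac{\xi'R}\xi\Big)^2+\int\log(t+z)\,\mu_{q,u}({\rm d}t).
\]
It remains to show that $\Xi<0$.

\paragraph{The sign of the exponent.} Let $s=s(-z)>0$, defined as a limit if $-z$ is the edge of the support. Since $s(\lambda)$ increases below the support, Eq.~\eqref{eq:stieltjes} gives $Q(s)=-z$ and $\partial_sQ(s)\ge0$. Further,
\[
\int\log(t+z)\,\mu_{q,u}({\rm d}t)=\alpha sz-\log(\alpha s)-1+\alpha\log(1+\xi's)-\frac\alpha2R^2\xi''s^2 .
\]
Indeed, the right-hand side is stationary in $s$, so both sides have derivative $\alpha s$ in $z$. Both equal $\log z+o(1)$ as $z\to\infty$. Introduce
\[
X=Rs\sqrt{\frac{\alpha\xi'}q},\qquad Y=\frac{R(1+\xi's)}{\sqrt\xi},\qquad\chi_1=\frac{q\xi'}\xi,\qquad\chi_2=\frac{q\xi''}{\xi'},\qquad\chi_3=1+\chi_2-\chi_1=\frac{q\sigma}{\xi'},
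\]
and the functions $\mathsf k(t)=t^2-1-2\log t$ and $\mathsf s(t)=t-1/t$. Complete the square in $z/R+\xi'R/\xi$, and then substitute $z=-Q(s)$. This gives
\[
2\Xi=\mathsf k(X)-\Psi,\qquad\Psi=\alpha\,\mathsf k(Y)+\frac1{\chi_3}\big(\mathsf s(X)-\sqrt{\alpha\chi_1}\,\mathsf s(Y)\big)^2 .
\]
The condition $\partial_sQ\ge0$ reads $X^{-2}\ge\chi_2+\chi_1Y^{-2}$. The condition $q<q_\RS$ reads $\chi_1+\chi_2<1$.

Define $\Theta$ by $\mathsf s(t)^2=\Theta(t^{-2})\,\mathsf k(t)$. By Taylor's formula,
\[
\frac1{\Theta(w)}=\frac{1-w+w\log w}{(1-w)^2}=\int_0^1\Big(1+\frac{\tau w}{1-\tau}\Big)^{-1}\de\tau .
\]
So $\Theta$ is a harmonic mean of non-proportional affine functions. It is increasing and strictly concave, with $\Theta(0)=1$ and $\Theta(1)=2$. Jensen's inequality at the points $0,1,Y^{-2}$ gives
\[
\Theta(X^{-2})>(1-\chi_1-\chi_2)+2\chi_2+\chi_1\Theta(Y^{-2})=\chi_3+\chi_1\Theta(Y^{-2}).
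\]
By Cauchy--Schwarz, $\mathsf s(X)^2\le(\chi_3+\chi_1\Theta(Y^{-2}))\Psi$. Therefore $\mathsf k(X)<\Psi$ unless $\Psi=0$, that is, unless $X=Y=1$. In that case $R=\sqrt\xi-\sqrt{q\xi'/\alpha}$, so $u=u_\RS(q)$, which we excluded.\qed

\subsection{Proof of Proposition \ref{prop:window}}

Number the steps from $0$ to $N$. Let $\tilde h$ be a smooth function, with bounded derivatives, that equals $h(r\vartheta/|\vartheta|)$ for $\vartheta$ near the unit sphere. At $\theta$ its gradient is $\hat g$ and its Hessian is $\hat M+O(|\hat g|)$. During the $N$ steps the radius changes by at most $T\eta$.

We have $v^k=\eta r_kf_{i_k}\nabla f_{i_k}$, evaluated at $r_k\theta^k$. Hence $|v^k|\le C\eta|f_{i_k}|\le C\eta$, and the conditional mean of $|v^k|^2$ is at most $C\eta^2/n$. Consequently $\sum_k|v^k|^2$ has $L^4$ norm at most $C_T\eta$. Expanding the normalization in \eqref{eq:SGD},
\[
\theta^{k+1}=\theta^k-\frac\eta n\nabla\tilde h(\theta^k)-\zeta^k+O\big(|v^k|^2+T\eta^2/n\big).
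\]
Here $\zeta^k$ is the tangential part of $v^k$ minus its conditional mean. By the Burkholder--Davis--Gundy inequality, the maximal partial sum of the $\zeta^k$ has $L^4$ norm at most $C_T\sqrt\eta$. By Gronwall's lemma, the iterates stay within $C_T\sqrt\eta$, in $L^4$, of the gradient flow of $\tilde h$ started at $\theta$ and run for time $T$.

At time $t$ the gradient along this flow has norm between $e^{-Ct}|\hat g|$ and $e^{Ct}|\hat g|$. This proves \eqref{eq:var}, by a second-order expansion of $\tilde h$ at the endpoint of the flow. It also gives
\begin{equation}\label{eq:large}
\E D\le-c|\hat g|^2+C_T\sqrt\eta .
\end{equation}

For small gradients we need a finer bound. Put $\varsigma=|\hat g|+\sqrt\eta$ and $y^k=\theta^k-\theta$, so that $\|y^k\|_{L^4}\le C_T\varsigma$. Compare $y^k$ with the linear recursion
\[
\hat y^{k+1}=\hat y^k-\frac\eta n(\hat g+\hat M\hat y^k)-\hat\zeta^k,\qquad\hat y^0=0,
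\]
where $\hat\zeta^k$ is defined like $\zeta^k$, with the same index $i_k$, but at $(r,\theta)$. The conditional mean of $|\zeta^k-\hat\zeta^k|^2$ is at most $C(\eta^2/n)(|y^k|+T\eta)^2$. The error in the linearized gradient is $O(|y^k|^2+|\hat g||y^k|)$. Gronwall's lemma now gives $\|y^N-\hat y^N\|_{L^2}\le C_T\varsigma^2$. With $\mathcal Q(y)=\<\hat g,y\>+\frac12\<y,\hat My\>$, it follows that
\[
\E D\le\mathcal Q(\E\hat y^N)+\frac12\Tr\big(\hat M\,{\rm Cov}(\hat y^N)\big)+C_T\varsigma^3 .
\]
The sequence $\E\hat y^k$ is gradient descent on $\mathcal Q$, so the first term is at most $-c|\hat g|^2$. The $\hat\zeta^k$ are independent with covariance $(\eta^2/n)(\hat\Sigma-\hat g\hat g^\sT/n)$. So the second term equals
\[
\frac{\eta^2}{2n}\sum_{k<N}\Tr\Big(\hat M\big(1-\tfrac\eta n\hat M\big)^{2k}\hat\Sigma\Big)+O_T(\varsigma^3)
=\frac\eta4\Tr\big((1-e^{-2T\hat M})\hat\Sigma\big)+O_T(\varsigma^3).
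\]
Since $\Tr\hat\Sigma\le C$, this proves \eqref{eq:drift} when $|\hat g|$ is below a small constant depending on $T$. Above that constant, \eqref{eq:drift} follows from \eqref{eq:large} for small $\eta$, because the trace term is at most $C_T\eta$.\qed

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:plain}}

Fix a small $\eps>0$. Take $\gamma$ from Proposition \ref{prop:RS}, and then $\gamma'$ from Proposition \ref{prop:noise}. Fix $G$ for which both propositions and \eqref{eq:inj} hold, and for which $|h(0)-\xi_0/2|\le\eps$. The remaining $G$ contribute $o(1)$ to the expectations.

Split the run into $J=1/(T\eta)$ windows of $Tn/\eta$ steps. We ignore rounding, since Proposition \ref{prop:window} is uniform for $T$ in compact sets. Let $x_j$ be the iterate, multiplied by the current radius, at the start of window $j$. A subscript $j$ on $q,h,z,\hat g,\hat M,\hat\Sigma$ means evaluation at $x_j$, and $D_j$ is the variable $D$ for window $j$.

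\paragraph{Most windows start at approximate minima.} The changes of radius alter $h$ by at most $C$ in total, and $h$ is bounded. Summing \eqref{eq:drift} therefore gives
\begin{equation}\label{eq:averages}
\frac1J\sum_j\E|\hat g_j|^2\le CT\eta,\qquad\frac1J\sum_j\E\Tr\big(e^{-2T\hat M_j}\hat\Sigma_j\big)\le CT .
\end{equation}
Call $j$ \emph{bad} if $q_j\ge\eps$, $h_j\ge\eps$ and $x_j$ is not a $\gamma$-minimum. By Proposition \ref{prop:noise}, a bad index has $|\hat g_j|^2\ge\eps\gamma'^2$ or $\Tr(e^{-2T\hat M_j}\hat\Sigma_j)\ge\eps\gamma'e^{\eps\gamma T}$. So the expected fraction of bad indices is at most $C_\eps T(\eta+e^{-\eps\gamma T})$.

\paragraph{The noise adds little energy.} By \eqref{eq:drift}, $D_j$ is at most $C\eta$ plus a martingale difference. By \eqref{eq:var} and \eqref{eq:averages}, these differences have total variance at most $C_T\eta$. The same bounds show that the direction moves by at most $C_T\sqrt\eta$ per window on average. Doob's inequality then gives a random variable $\mathcal E\ge0$, with $\E\mathcal E\le C/T+C_T\sqrt\eta$, such that
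\begin{equation}\label{eq:path}
h_j-h_i\le-\frac12\sum_{l=i}^{j-1}z_l\,(q_{l+1}-q_l)+\mathcal E\qquad\text{for all }i\le j\text{ with }q_i\ge\eps .
\end{equation}
Each term of the sum is at most $C/J$ in absolute value. Take $T$ large and then $\eta$ small. With probability at least $1-\eps$, we then have $\mathcal E\le\eps$ and at most $\eps^2J$ bad indices. We work on this event.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $i_0$ be the first index with $q_{i_0}\ge q_*\vee\eps$. We claim that $h_{i_0}\le u(q_{i_0})+o_\eps(1)$. If $q_*=0$, both sides equal $\xi_0/2+o_\eps(1)$. If $q_*>0$, some index $i$ with $q_i\in[q_*-2\eps,q_*-\eps]$ is not bad. Then $h_i\le u_\RS(q_i)+\eps$ by Proposition \ref{prop:RS}, and the claim follows from \eqref{eq:path}.

Let $i\ge i_0$ be the last index with $h_i\le u(q_i)+\eps$, or $i=i_0$ if there is none. If $l>i$ is not bad, then $x_l$ is a $\gamma$-minimum. Since $\Phi$ is non-increasing in its second argument,
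\[
-z_l/2\le\Phi(q_l,h_l)+\eps\le\Phi(q_l,u(q_l))+\eps=u'(q_l)+\eps .
\]
Inserting this in \eqref{eq:path} gives $h_J\le u(1)+o_\eps(1)$. This is the required upper bound. The matching lower bound follows from Theorem \ref{thm:lower}, because SGD makes $En(d+1)=O(d^2)$ measurements.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:plain}]
Now all $q_j$ equal one, so \eqref{eq:path} gives $h_J\le h_i+\eps$ for every $i$. Choose $i$ that is not bad. It suffices to show that a $\gamma$-minimum $x\in\S^{d-1}$ with $h(x)\ge\eps$ has $h(x)\le\bar u+o_\eps(1)$. In case (b) this is Proposition \ref{prop:RS}.

In case (a), let $R=|f(x)|\ge\sqrt{2\eps}$. Euler's identity gives $z=p\<f(x),f(0)-f(x)\>$. Note that $pI=2\sqrt{\xi''(1)}$. By \eqref{eq:gmin} and \eqref{eq:Phibounds},
\[
pR\,(|f(0)|-R)\ge z\ge pRI\sqrt{1/\alpha-1}-\gamma .
\]
Dividing by $pR$ yields $R\le\sqrt{\xi_0}-I\sqrt{1/\alpha-1}+C\sqrt\eps$.
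\end{proof}

\section{Analysis of general algorithms: Proof of Theorem \ref{thm:lower}}\label{sec:lower}

Suppose the theorem fails. Fixing the seeds, we obtain a sequence of dimensions and of deterministic algorithms with $t_{\max}=o(d^3)$ measurements, whose output $x$ satisfies
\[
\P(\mathcal S)\ge e^{-o(d)},\qquad\mathcal S=\{h(x)\le u_\alg-\eps\}.
\]
In particular $u_\alg>0$. We may also assume $\xi'(0)>0$. Otherwise, replace $\xi(t)$ by $\xi(t)+\beta t$ for small $\beta$, keeping the same $G$. This changes $h$ by $O(\sqrt\beta)$ on the event \eqref{eq:inj}. It changes $u_\alg$ by $o_\beta(1)$, because $q_*\to0$ and $\Phi$ changes by at most $\beta/2$.

\emph{In this section, `whp' and $o_P(1)$ refer to $\P(\,\cdot\,|\,\mathcal S)$.} A union of $e^{o(d)}$ events of $\P$-probability $e^{-cd}$ is still negligible. We pass to a subsequence finitely many times without comment.

The plan is to split $x$ into a bounded number of orthogonal increments, each unpredictable from what was measured before it. Along each increment $f$ is nearly quadratic, and Gordon's inequality bounds the progress. At the same time we build a test vector $\ell$ for the inequality $h(x)\ge\<\ell,f(x)\>-|\ell|^2/2$.

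\subsection{Known and unpredictable vectors}

\emph{Advice} is any function of $G$ that takes $e^{o(d)}$ values. An \emph{experiment} consists of advice and, for each of its values, a deterministic adaptive measurement procedure. We run the procedure selected by the advice, and write $W\subseteq\cK$ for the span of the measured vectors.

An object is \emph{known} if it is a function of the answers, of the advice, and possibly of further advice. A random vector is \emph{bounded} if its norm is at most a constant whp. A bounded vector $y$ is \emph{unpredictable} if $\<y,v\>=o_P(1)$ for every bounded known $v$.

A \emph{list} is a set $\cL$ of $e^{o(d)}$ vectors of norm at most one. We write $\|y\|_\cL=\max_{v\in\cL}|\<y,v\>|$. If $y$ is unpredictable and $\cL$ is known, then $\|y\|_\cL=o_P(1)$, since advice can name the maximizer. Using a net, we get $P_Uy=o_P(1)$ for every known subspace $U$ of dimension $o(d)$. Also, $By$ is unpredictable if $B$ is known and has bounded operator norm.

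\begin{lemma}\label{lem:proj}
For every bounded $v$ there is, along a subsequence, a known vector $\Pi v$, obeying the same norm bound, such that $v-\Pi v$ is unpredictable.
\end{lemma}

\begin{proof}
Truncate $v$ so that the bound always holds. Let $e_d(\gamma)$ be the infimum of $\E|v-m|^2$ over known $m$ whose further advice takes at most $e^{\gamma d}$ values. Along a subsequence, $e_d(1/i)$ converges for every integer $i$, and the limits increase to some $e_\infty$. Choose $\gamma_d\to0$ so slowly that $e_d(\gamma_d)\to e_\infty$, and let $m$ be a near-minimizer for $\gamma_d$. Projecting onto a ball, we may assume $m$ obeys the norm bound.

Every known $m'$ has $\liminf\E|v-m'|^2\ge e_\infty$. Given a known $w$ with $|w|\le1$, apply this to $m'=m+\beta\,{\rm sign}(\<v-m,w\>)w$, where the sign is one more bit of advice. We obtain $\limsup\E|\<v-m,w\>|\le\beta/2$ for every $\beta>0$. Set $\Pi v=m$.
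\end{proof}

The next lemma removes the bias caused by selecting a point adaptively. It matters that the correction is itself known.

\begin{lemma}\label{lem:shift}
Let $Z$ be known, with values in a deterministic finite set $\cZ$. For $a\in\cZ$ let $\mathsf B_a\subseteq\cK$ have standard Gaussian measure at most $e^{-cd}$. Then there is a known $\mathsf e\in W$ such that, whp,
\[
|\mathsf e|^2\le4\log|\cZ|+8d\qquad\text{and}\qquad G-\mathsf e\notin\mathsf B_Z .
\]
Suppose further that $\log|\cZ|=O(d\log d)$ and that every $\mathsf B_a$ contains the complement of the event \eqref{eq:inj}. Then $\<\mathsf e^{(k)},v_0\otimes\dots\otimes v_k\>=o_P(\sqrt d)$ whenever the $v_i$ are bounded and one of them is unpredictable.
\end{lemma}

\begin{proof}
Fix the values of all advice, and work under $\P$. By Gram--Schmidt, the measured vectors $w_s$ may be taken orthonormal, or zero when a measurement is redundant. Using auxiliary randomness, realize the answers as unit-time increments of a Brownian motion $X$, with independent increments for the redundant steps. Given $X$, the vector $P_W^\perp G$ is standard Gaussian in $W^\perp$.

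Condition on $\{Z=a\}$, which is an event determined by $X$. By Girsanov's theorem, in F\"ollmer's form \cite{Fol85,Leh13}, there is an adapted drift $\mathsf d_t$ such that $X^0=X-\int\mathsf d_t\de t$ is a Brownian motion under the conditional law. Almost surely under that law,
\[
\P(Z=a)^{-1}=\exp\Big(\int\mathsf d_t\de X^0_t+\frac12\int\mathsf d_t^2\de t\Big).
\]
Put $\mathsf e=\sum_sw_s\int_{s-1}^s\mathsf d_t\de t$. Then $G-\mathsf e=\sum_s(X^0_s-X^0_{s-1})w_s+P_W^\perp G$. Each $w_s$ is determined at time $s-1$. Computing the characteristic function by successive conditioning shows that $G-\mathsf e$ is standard Gaussian given $Z=a$. Moreover,
\[
\P(Z=a)^{1/2}\,e^{|\mathsf e|^2/8}\le\exp\Big(-\frac12\int\mathsf d_t\de X^0_t-\frac18\int\mathsf d_t^2\de t\Big),
\]
and the right-hand side has conditional mean at most one. Hence $\E e^{|\mathsf e|^2/8}\le\sum_a\P(Z=a)^{1/2}\le|\cZ|^{1/2}$. The first claim thus fails with probability at most $e^{-d}+e^{-cd}$. Take a union bound over the advice, and fix a good value of the auxiliary randomness by Fubini's theorem.

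For the second claim, note that $\|\mathsf e\|_*\le C\sqrt d$ whp. Unfold $\mathsf e^{(k)}$ as a matrix along the unpredictable argument $v_i$, and let $U$ be spanned by its top $\lceil\sqrt d\rceil$ singular vectors on that side. The component $P_Uv_i$ is $o_P(1)$. On $U^\perp$ the matrix has norm at most $|\mathsf e|/d^{1/4}=o(\sqrt d)$.
\end{proof}

The bound on the number of measurements enters through the next lemma, which is proved in Appendix \ref{app:list}.

\begin{lemma}\label{lem:list}
Fix $r\ge1$. Let $\mathsf L$ be a linear map from $(\R^N)^{\otimes r}$ to a Euclidean space, with $\|\mathsf L\|_{\rm op}\le1$ and $\|\mathsf L\|_F^2\le\eps_NN^r$, where $\eps_N\to0$. There is a list $\cL$ of size $e^{o(N)}$ such that, for all $y_1,\dots,y_r$ in the unit ball,
\[
|\mathsf L(y_1\otimes\dots\otimes y_r)|\le C_r\max_i\|y_i\|_\cL+o(1).
\]
The $o(\cdot)$ terms depend only on $r$ and $(\eps_N)$.
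\end{lemma}

Let $\phi(x)=\bigoplus_k\sqrt{\xi_k}\,x^{\otimes k}$, so that $\<\ell,F(x)\>=\<G,\ell\otimes\phi(x)\>$. Let $\phi_{\ge i}(m;y)$ be the part of $\phi(m+y)$ of degree at least $i$ in $y$, and set
\[
\psi(m,y,\ell,\nu)=\ell\otimes\phi_{\ge3}(m;y)+\nu\otimes\phi_{\ge2}(m;y).
\]
Suppose $\dim W=o(d^3)$ and $m,\ell$ are bounded. Then there is a list $\cL(W,m,\ell)$, with a part in $\R^d$ and a part in $\R^n$, such that for all bounded $y,\nu$,
\begin{align}
|P_W\psi(m,y,\ell,\nu)|&\le C\|y\|_\cL+C\|\nu\|_\cL+o(1),\label{eq:vis3}\\
\frac1n\sum_{i\le n}\big|P_W\big(e_i\otimes\phi_{\ge2}(m;y)\big)\big|^2&\le C\|y\|_\cL^2+o(1).\label{eq:vis2}
\end{align}
To see this, apply Lemma \ref{lem:list} with $N=n+d$ to each homogeneous term. In \eqref{eq:vis3} the terms have order at least three and squared Frobenius norm $O(\dim W)$. In \eqref{eq:vis2} they have order at least two and squared Frobenius norm $O(\dim W/n)$. Rounding $(P_W,m,\ell)$ to a fine finite net makes the choice of the list measurable.

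\subsection{A deterministic inequality}

Let $0\le q_0\le\dots\le q_{J-1}=q_J=1$. Write $a_j=q_{j+1}-q_j$, $\xi_j'=\xi'(q_j)$ and $\xi''_j=\xi''(q_j)$. Given numbers $k_j\ge0$, put $\rho_j=\sum_{i<j}k_i$, $\kappa_0=\xi(q_0)$, $\tau_0=0$, and
\begin{gather*}
\kappa_{j+1}=\xi(q_{j+1})-\xi(q_j)-\xi_j'a_j,\qquad\tau_{j+1}=\rho_{j+1}(\xi'_{j+1}-\xi_j')-\rho_j\xi_j''a_j,\\
S_j=\kappa_j+\xi_j'a_j,\qquad R_j=\tau_j+\xi_j'k_j+\rho_j\xi_j''a_j .
\end{gather*}
Each $R_j$ is non-decreasing in the $k_i$. The following is proved in Appendix \ref{app:sum}.

\begin{lemma}\label{lem:sum}
Assume $\xi'(0)>0$ and $u_\alg>0$. One can choose $k_j$, as a function of $q_0,\dots,q_{j+1}$, so that $\rho_J\le C$ and
\[
\sum_{j<J}\Big(\sqrt{k_jS_j}-\sqrt{a_jR_j/\alpha}\Big)-\frac{\rho_J}2\ge u_\alg .
\]
\end{lemma}

\subsection{Decomposing the output}

Fix a small $\delta>0$ and let $J=2\lceil2/\delta^2\rceil+1$. Constants below do not depend on $\delta$. We define experiments for stages $j=0,\dots,J$, each extending the previous one. Stage $j$ has measured space $W_j$ and includes the first $t_j$ measurements of the algorithm. With $\Pi_j$ given by Lemma \ref{lem:proj}, put
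\[
m_j=\Pi_jx,\qquad y_j=m_{j+1}-m_j,\qquad B_j={\rm D}f(m_j),\qquad A_j=\nabla^2\<\ell_j,f\>(m_j),
\]
where $\ell_j\in\R^n$ is defined below and is known at stage $j$. Stage $0$ measures nothing, and $\ell_0=0$.

Given stage $j$ and $t\ge t_j$, let $W(t)$ be the span of $W_j$, of the $O(d^2)$ measurements that reveal $f(m_j),B_j,A_j$, and of the first $t$ measurements of the algorithm. Let $\cL(t)=\cL(W(t),m_j,\ell_j)$. If $j\ge1$, enlarge it by $B_{j-1}^\sT v/(1\vee\|B_{j-1}\|_{\rm op})$ for each of its vectors $v\in\R^n$. There are two cases.
\begin{itemize}
\item If $j=0$ or $|y_{j-1}|>\delta$, we pause the algorithm: $t_{j+1}=t_j$.
\item Otherwise $t_{j+1}$ is the first $t\ge t_j$ with $\|x-m_j\|_{\cL(t+1)}>\delta$, or $t_{\max}$ if there is none.
\end{itemize}
Stage $j+1$ measures $W_{j+1}=W(t_{j+1})$. Its advice includes $t_{j+1}$ and all the advice used so far.

The increment $y_j=(x-m_j)-(x-m_{j+1})$ is unpredictable at stage $j$ and known at stage $j+1$. So the increments are asymptotically orthogonal, and $\sum_j|y_j|^2\le1+o_P(1)$.

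Suppose that the second case occurs and $t_{j+1}<t_{\max}$. The list $\cL(t_{j+1}+1)$ is known at stage $j+1$, because the next query is determined by the earlier answers. Hence $|y_j|\ge\delta-o_P(1)$. Until the algorithm has finished, one of any two consecutive increments therefore has norm at least $\delta-o_P(1)$. It follows that $t_{J-1}=t_{\max}$ whp, and so $m_{J-1}$ and $m_J$ equal $x+o_P(1)$.

Set $q_j=\max_{i\le j}|m_i|^2$ for $j\le J-2$, and $q_{J-1}=q_J=1$. Then $q_j=|m_j|^2+o_P(1)$ and $a_j=|y_j|^2+o_P(1)$. Take $k_j$ from Lemma \ref{lem:sum}, and define
\[
v_j=f(m_j)+B_jy_j,\qquad\tilde v_j=v_j-\Pi_jv_j,\qquad
\nu_j=\sqrt{k_j}\,\frac{\tilde v_j}{|\tilde v_j|}{\bf 1}\big\{|\tilde v_j|>\sqrt{\delta k_j}\big\},\qquad\ell_{j+1}=\ell_j+\nu_j .
\]
The vector $\nu_j$ is $\tilde v_j$ times a scalar of size at most $\delta^{-1/2}$. It is therefore unpredictable at stage $j$ and known at stage $j+1$. In particular $|\ell_j|^2\le\rho_j+o_P(1)$.

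We claim that, for $\cL=\cL(t_{j+1})$,
\begin{equation}\label{eq:smalllist}
\|y_j\|_\cL\le\delta+o_P(1),\qquad\|\nu_j\|_\cL\le C\sqrt\delta+o_P(1).
\end{equation}
On the event $t_{j+1}=t_j$, the list is $\cL(t_j)$, which is known at stage $j$, and both norms are $o_P(1)$. Otherwise $\|x-m_j\|_\cL\le\delta$ by the stopping rule. Since $\|x-m_{j+1}\|_\cL=o_P(1)$, this gives the first bound. In this case also $|y_{j-1}|\le\delta$, so $v_j=f(m_{j-1})+B_{j-1}y_j+O(\delta)$. At stage $j$ the first term is known and the second is unpredictable. By Pythagoras, $|\tilde v_j-B_{j-1}y_j|\le C\delta+o_P(1)$. The enlargement of the list now gives $\|\tilde v_j\|_\cL\le C\delta+o_P(1)$, and the second bound follows.

\subsection{The gain in one stage}

\begin{proposition}\label{prop:step}
For each $j<J$, with $a_{-1}=0$,
\[
\<\ell_{j+1},f(m_{j+1})\>-\<\ell_j,f(m_j)\>\ge\sqrt{k_jS_j}-\sqrt{a_jR_j/\alpha}-C\delta^{1/9}(a_{j-1}+a_j+k_j)-o_P(1).
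\]
\end{proposition}

Summing over $j$ and using Lemma \ref{lem:sum}, we obtain
\[
h(x)\ge\<\ell_J,f(x)\>-\tfrac12|\ell_J|^2\ge u_\alg-C\delta^{1/9}-o_P(1).
\]
For small $\delta$ this contradicts the definition of $\mathcal S$. So Theorem \ref{thm:lower} follows from the proposition.

\begin{proof}[Proof of Proposition \ref{prop:step}]
With $\psi=\psi(m_j,y_j,\ell_j,\nu_j)$, the left-hand side equals
\begin{equation}\label{eq:taylor}
\<\nu_j,v_j\>+\<\ell_j,B_jy_j\>+\tfrac12\<y_j,A_jy_j\>+n^{-1/2}\<G,\psi\>.
\end{equation}
By the definition of $\nu_j$, the first term is at least $\sqrt{k_j}\,|\tilde v_j|-\sqrt\delta\,k_j-o_P(1)$.

\emph{Step 1: the remainder.} By \eqref{eq:vis3} and \eqref{eq:smalllist}, $|P_{W_{j+1}}\psi|\le C\sqrt\delta$ whp. Let $Z$ be the nearest point to $(m_j,y_j,\ell_j,\nu_j)$ in a $\sqrt\delta$-net, so that $\log|\cZ|\le Cd\log(1/\delta)$. Apply Lemma \ref{lem:shift} at stage $j+1$, with $\mathsf B_a=\{|\<\cdot,\psi(a)\>|>\sqrt{\delta d}\}$. Whp,
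\[
|\<G,\psi\>|\le|\<G,\psi-\psi(Z)\>|+|\<G-\mathsf e,\psi(Z)\>|+|\mathsf e|\,|P_{W_{j+1}}\psi(Z)|\le C\sqrt{d\,\delta\log(1/\delta)}.
\]
So the last term of \eqref{eq:taylor} is at most $C\delta^{1/3}$ in absolute value. By \eqref{eq:inj} it is also at most $C(a_j+k_j)^{3/2}+o_P(1)$. Combining the two bounds gives $C\delta^{1/9}(a_j+k_j)+o_P(1)$.

\emph{Step 2: the unmeasured part of the residual.} From now on, `known' and `unpredictable' refer to stage $j$. For $j\ge1$ let
\[
\mathsf c=f(m_j)-f(m_{j-1})-B_{j-1}y_{j-1},\qquad\mathsf b=(B_j-B_{j-1})^\sT\ell_j-A_{j-1}y_{j-1}.
\]
For $j=0$ let $\mathsf c=f(m_0)$ and $\mathsf b=0$, with $m_{-1}=0$, $y_{-1}=m_0$ and $\ell_{-1}=\nu_{-1}=0$. The subtracted vectors are known, so $\<\ell_j,B_jy_j\>=\<\mathsf b,y_j\>+o_P(1)$.

With the base points held fixed, $\mathsf c,\mathsf b,B_j,A_j$ are linear functions of $G$. We write $\mathsf c[G']$, and so on, for their values at another array $G'$. Let $\mathsf c^\circ=\mathsf c[P^\perp_{W_j}G]$. For fixed advice and given the answers, $\mathsf c^\circ$ is a centered Gaussian vector with covariance at most $C/n$ times the identity. The trace of this covariance is $\kappa_j+o_P(1)$ minus the left-hand side of \eqref{eq:vis2} at $(W_j,m_{j-1},y_{j-1})$. By \eqref{eq:smalllist}, the subtracted amount is at most $C\min(\delta^2,a_{j-1}^2)+o_P(1)$. It is zero if $j=0$. Gaussian concentration and a union bound over the advice show that $\mathsf c^\circ$ is unpredictable, and that
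\begin{equation}\label{eq:fresh}
|\mathsf c^\circ|^2\ge\kappa_j-C\delta a_{j-1}-o_P(1).
\end{equation}
Since $f(m_j)-\mathsf c^\circ$ is known, we have $\tilde v_j=\mathsf c^\circ+B_jy_j-\lambda$ for a bounded known $\lambda$.

\emph{Step 3: Gordon's inequality.} Consider deterministic values of $(m_{j-1},y_{j-1},\ell_{j-1},\nu_{j-1},\lambda,a_j,k_j)$ with $m_{j-1}\perp y_{j-1}$ and $\ell_{j-1}\perp\nu_{j-1}$. In this step $q_j,\rho_j,\kappa_j,\tau_j$ are computed from the norms of these vectors. Let $U={\rm span}(m_{j-1},y_{j-1})$ and $U'={\rm span}(\ell_{j-1},\nu_{j-1},\lambda)$. For $y\perp U$ and $\nu\perp U'$, with $|y|^2=a_j$ and $|\nu|^2=k_j$, define
\[
\mathcal X(y,\nu)=\<\nu,\mathsf c\>+\<\mathsf b,y\>+\<\nu,B_jy\>+\tfrac12\<y,A_jy\>.
\]
For a standard Gaussian array the four terms are independent, as they involve orthogonal components of $\cK$. Writing $s=\<y,y'\>$ and $t=\<\nu,\nu'\>$, we find
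\[
n\,\E\mathcal X(y,\nu)\mathcal X(y',\nu')=\kappa_jt+\tau_js+\xi_j'st+\tfrac12\rho_j\xi_j''s^2 .
\]
Add to $\mathcal X$ an independent Gaussian constant of variance $(\xi_j'a_jk_j+\frac12\rho_j\xi_j''a_j^2)/n$. The expression above becomes
\[
S_jt+R_js+\xi_j'(a_j-s)(k_j-t)+\tfrac12\rho_j\xi_j''(a_j-s)^2 .
\]
The last two terms are non-negative and vanish when $y=y'$. By Gordon's inequality \cite{Gor85}, $\E\min_y\max_\nu\mathcal X$ is at least the same quantity for the linear process with covariance $(S_jt+R_js)/n$. That quantity is $\sqrt{k_jS_j}-\sqrt{a_jR_j/\alpha}-o(1)$. By concentration, for any $\beta>0$ the following hold outside a set of Gaussian measure $e^{-c_\beta d}$:
\begin{equation}\label{eq:gordon}
\min_y\max_\nu\mathcal X(y,\nu)\ge\sqrt{k_jS_j}-\sqrt{a_jR_j/\alpha}-\beta,\qquad|\mathsf c|^2\le\kappa_j+\beta,\qquad\text{and \eqref{eq:inj}.}
\end{equation}

\emph{Step 4: transfer to the actual point.} Take a $1/d$-net of the bounded tuples considered in Step 3. The actual tuple is within $o_P(1)$ of a known point $Z$ of this net; the rounded scalars $a_j,k_j$ are supplied as advice. Lemma \ref{lem:shift} gives a known $\mathsf e$ such that $G-\mathsf e$ satisfies \eqref{eq:gordon} at $Z$, whp. Since $|\nu_i|^2\le k_i$ for all $i$, the parameter $R_j$ of $Z$ is at most the one in the statement, up to $o_P(1)$.

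The vector $y_j$ is unpredictable, so it lies within $o_P(1)$ of an admissible $y$. By the second part of Lemma \ref{lem:shift}, replacing $G-\mathsf e$ by $G$ changes $B_jy_j$, $\<\mathsf b,y_j\>$ and $\<y_j,A_jy_j\>$ by $o_P(1)$. Finally, $\mathsf c[G-\mathsf e]-\mathsf c^\circ=\mathsf c[P_{W_j}G-\mathsf e]$ is known and bounded, hence asymptotically orthogonal to $\mathsf c^\circ$. By \eqref{eq:fresh} and \eqref{eq:gordon}, its squared norm is at most $C\delta a_{j-1}+\beta+o_P(1)$.

Use $|\tilde v_j|\ge|P_{U'}^\perp(\mathsf c^\circ+B_jy_j)|-o_P(1)$ and let $\beta\to0$. We obtain
\[
\sqrt{k_j}\,|\tilde v_j|+\<\mathsf b,y_j\>+\tfrac12\<y_j,A_jy_j\>\ge\sqrt{k_jS_j}-\sqrt{a_jR_j/\alpha}-C\sqrt{\delta a_{j-1}k_j}-o_P(1).
\]
Substituting into \eqref{eq:taylor} completes the proof.
\end{proof}

\section{Conclusion and future directions}\label{sec:conclusion}

In the GE model, a bounded number of epochs of SGD with norm warm-up achieves the best energy available to any method that uses $o(d^2)$ gradients or $o(d)$ Hessians. The constant $\alpha_\alg$, first derived for an algorithm designed from spin glass theory, is thus also the interpolation threshold of SGD. Several questions remain.
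\begin{enumerate}
\item \emph{Plain SGD.} We do not know its exact limiting energy when $q_\RS<1$, or whether warm-up is ever strictly necessary.
\item \emph{Longer runs.} Theorem \ref{thm:lower} stops at order $d^2$ iterations. It does not settle the conjecture of \cite{MS23} that all polynomial-time algorithms fail above $\alpha_\alg$.
\item \emph{Other models.} The warm-up argument works because the edge of the Hessian spectrum depends only on the radius and the energy. It would be valuable to identify neural networks in which a few scalars play the same role.
\end{enumerate}

\appendix

\section{Proof of Lemma \ref{lem:list}}\label{app:list}

We use induction on $r$, and write $\mathsf L(y)=\mathsf L(y_1\otimes\dots\otimes y_r)$. Let $g_1,\dots,g_r$ be independent $\normal(0,I_N/N)$. For a proper subset $S$ of $\{1,\dots,r\}$, let $\mathcal N_S(y)^2$ be the mean of $|\mathsf L(y)|^2$ after replacing $y_i$ by $g_i$ for all $i\notin S$.

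We have $\mathcal N_\emptyset^2\le\eps_N$. For $S\neq\emptyset$, $\mathcal N_S(y)=|\mathsf L_S(\otimes_{i\in S}y_i)|$ for a linear map with $\|\mathsf L_S\|_{\rm op}\le1$ and $\|\mathsf L_S\|_F^2\le\eps_NN^{|S|}$. By induction there is a list $\cL_0$ with $\mathcal N_S(y)\le C_r\max_i\|y_i\|_{\cL_0}+o(1)$ for all proper $S$. If $r=1$, take $\cL_0=\{0\}$. Choose $\beta\to0$ so slowly that $\beta^{-2}\log(5|\cL_0|)=o(N)$. Let $\mathcal Y$ be the set of tuples with $|y_i|\le1$ and $\|y_i\|_{\cL_0}\le\beta$ for all $i$.

\paragraph{The image of $\mathcal Y$ has a small net.} By multilinearity, $\E|\mathsf L(y+\sigma g)-\mathsf L(y)|\le\sum_S\sigma^{r-|S|}\mathcal N_S(y)$. So we can let $\sigma\to\infty$ and $\omega\to0$ slowly, in such a way that for every $y\in\mathcal Y$ the set $\Omega_y=\{y':|\mathsf L(y')-\mathsf L(y)|\le\omega\}$ contains $y+\sigma g$ with probability at least $1/2$. The likelihood ratio of $y+\sigma g$ with respect to $\sigma g$ has second moment at most $e^{rN/\sigma^2}$. By Cauchy--Schwarz, $\P(\sigma g\in\Omega_y)\ge\frac14e^{-rN/\sigma^2}$. Points whose images are $3\omega$-separated have disjoint sets $\Omega_y$. Hence $\mathsf L(\mathcal Y)$ has a $3\omega$-net of size at most $4e^{rN/\sigma^2}=e^{o(N)}$.

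\paragraph{The bound on $\mathcal Y$.} For each nonzero point $w$ of the net, view $\mathsf L^\sT w/|w|$ as an $N\times N^{r-1}$ matrix. It has Frobenius norm at most one. Let $U_w$ be spanned by its top $\lceil\sqrt N\rceil$ left singular vectors. If $|\mathsf L(y)-w|\le3\omega$, then
\[
|\mathsf L(y)|\le\<w/|w|,\mathsf L(y)\>+6\omega\le|P_{U_w}y_1|+N^{-1/4}+6\omega .
\]
Let $\cL_1$ be the union of $1/2$-nets of the unit spheres of the $U_w$. It is a list, and $|\mathsf L(y)|\le2\|y_1\|_{\cL_1}+o(1)$ on $\mathcal Y$.

\paragraph{The general case.} Given $y_i$ in the unit ball, choose elements of $\cL_0$ greedily. Let $y_i'$ be the projection of $y_i$ orthogonally to the elements chosen so far. While $\|y_i'\|_{\cL_0}>\beta$, add a maximizer. Each addition lowers $|y_i'|^2$ by at least $\beta^2$, so there are at most $\beta^{-2}$ of them. At the end, $y'\in\mathcal Y$.

Let $\cL_2$ be the union of $1/2$-nets of the unit spheres of all spans of at most $\beta^{-2}$ elements of $\cL_0$. It is a list, and $|y_i-y_i'|\le2\|y_i\|_{\cL_2}$. Therefore
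\[
|\mathsf L(y)|\le|\mathsf L(y')|+\sum_i|y_i-y_i'|\le2\|y_1\|_{\cL_1}+(2r+4)\max_i\|y_i\|_{\cL_2}+o(1).
\]
Take $\cL=\cL_1\cup\cL_2$.\qed

\section{Proof of Lemma \ref{lem:sum}}\label{app:sum}

\subsection{A Parisi-type formula for $u_\alg$}

For a positive function $\Gamma$ on $[0,1]$ put
\[
V(q)=1+\int_q^1\xi''\Gamma,\qquad L=V+\xi'\Gamma,\qquad\rho(q)=\frac{\xi(0)}{L(0)^2}+\int_0^q\frac{\xi'}{L^2}.
\]
Note that $L'=\xi'\Gamma'$. We construct a continuous, piecewise $C^1$, non-increasing $\Gamma$ such that
\begin{gather}
\frac{\xi(0)}{L(0)}+\int_0^1\Big(\frac{\xi'}L-\frac1{\alpha\Gamma}\Big)=2u_\alg,\label{eq:parisi}\\
\frac1{\alpha\Gamma^2}=\frac{\xi'^2}{L^2}+\xi''\rho\qquad\text{wherever }\Gamma'\ne0 .\label{eq:marginal}
\end{gather}
Formula \eqref{eq:parisi} is an analogue of the extended Parisi formula of \cite{EMS21}.

Our assumptions give $q_*>0$ and $u>0$ on $[q_*,1]$. Define $s_*>0$ by $\xi's_*/(1+\xi's_*)=\sqrt{q_*\xi'/(\alpha\xi)}$, with $\xi,\xi'$ evaluated at $q_*$. Then
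\begin{equation}\label{eq:match}
2u(q_*)=\frac\xi{(1+\xi's_*)^2}=\frac\xi{1+\xi's_*}-\frac{q_*}{\alpha s_*}.
\end{equation}
If $q_*=1$, take $\Gamma\equiv s_*$.

If $q_*<1$, let $s(q)$ be the maximizer of $Q(\,\cdot\,;q,u(q))$ for $q\ge q_*$. It is the unique positive root of
\begin{equation}\label{eq:foc}
\frac1{\alpha s^2}=\frac{\xi'^2}{(1+\xi's)^2}+2u\xi'',
\end{equation}
and it is $C^1$. We have $s(q_*)=s_*$, because $\xi\xi'/q=\xi'^2+\xi\xi''$ at $q_*$. Set $\Gamma(q)=s(q)\exp(\int_q^1\xi''s)$ on $[q_*,1]$, so that $\Gamma=sV$ there, and let $\Gamma$ be constant on $[0,q_*]$. By \eqref{eq:ODE} and \eqref{eq:foc},
\[
\Big(\frac{2u}V\Big)'=\frac{\xi'}L-\frac1{\alpha\Gamma},\qquad\Big(\frac{2u}{V^2}\Big)'=\frac{\xi'}{L^2}\qquad\text{on }[q_*,1].
\]
Together with \eqref{eq:match}, the first identity gives \eqref{eq:parisi} and the second gives $\rho=2u/V^2$ on $[q_*,1]$. So \eqref{eq:foc} becomes \eqref{eq:marginal} on this interval. Differentiating it,
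\[
-2\Gamma'\Big(\frac1{\alpha\Gamma^3}-\frac{\xi'^3}{L^3}\Big)=\xi'''\rho+\frac{3\xi'\xi''}{L^2}\ge0 .
\]
The bracket is positive, since $\alpha\le1$ and $L>\xi'\Gamma$. Thus $\Gamma$ and $L$ are non-increasing.

\subsection{Summation}

Write $\Gamma_j,L_j,V_j$ for the values at $q_j$, and $I_j=[q_j,q_{j+1}]$. For $j\ge1$, let $\omega_j$ be the measure with density $\xi'-\xi'_{j-1}$ on $I_{j-1}$ and an atom $\xi_j'a_j$ at $q_j$. Let $\omega_0$ have an atom $\xi(0)$ at $0$, density $\xi'$ on $[0,q_0]$, and an atom $\xi_0'a_0$ at $q_0$. Each $\omega_j$ has mass $S_j$. Choose
\[
k_j=\int L^{-2}\de\omega_j .
\]
Since $L$ is non-increasing, $\rho_j\le\rho(q_j)\le C$. By Cauchy--Schwarz, $\sqrt{k_jS_j}\ge\int L^{-1}\de\omega_j$. Since $L\ge L_j$ on the support of $\omega_j$, also $k_jL_j\le\int L^{-1}\de\omega_j$. Using $q_{J-1}=1$, we get
\begin{equation}\label{eq:sumA}
\sum_{j<J}\big(2\sqrt{k_jS_j}-k_jL_j\big)\ge\frac{\xi(0)}{L(0)}+\int_0^1\frac{\xi'}L-\sum_{j<J}\xi_j'\int_{I_j}\Big(\frac1L-\frac1{L_j}\Big).
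\end{equation}

Next, $2\sqrt{a_jR_j/\alpha}\le a_j/(\alpha\Gamma_j)+\Gamma_jR_j$. The number $\tau_{j+1}$ is the integral over $I_j$ of the non-negative function $\rho_{j+1}\xi''-\rho_j\xi_j''$. Therefore
\[
\Gamma_{j+1}\tau_{j+1}\le\rho_{j+1}(V_j-V_{j+1})-\rho_j\xi_j''\int_{I_j}\Gamma .
\]
Summation by parts gives $\rho_J+\sum_j\rho_{j+1}(V_j-V_{j+1})=\sum_jk_jV_j$, because $V_J=1$. Hence
\begin{equation}\label{eq:sumB}
\rho_J+\sum_{j<J}2\sqrt{a_jR_j/\alpha}\le\sum_{j<J}\Big(k_jL_j+\frac{a_j}{\alpha\Gamma_j}+\rho_j\xi_j''\int_{I_j}(\Gamma_j-\Gamma)\Big).
\end{equation}

By \eqref{eq:parisi}, \eqref{eq:sumA} and \eqref{eq:sumB}, twice the left-hand side in the lemma is at least $2u_\alg+\sum_j\int_{I_j}\Delta_j$, where
\[
\Delta_j(q)=\frac1\alpha\Big(\frac1\Gamma-\frac1{\Gamma_j}\Big)-\xi_j'\Big(\frac1L-\frac1{L_j}\Big)-\rho_j\xi_j''(\Gamma_j-\Gamma).
\]
We have $\Delta_j(q_j)=0$. On $I_j$, Eq.~\eqref{eq:marginal} and the monotonicity of $\xi'$, $\xi''$ and $\rho$ give
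\[
\Delta_j'=-\Gamma'\Big(\frac1{\alpha\Gamma^2}-\frac{\xi_j'\xi'}{L^2}-\rho_j\xi_j''\Big)\ge0 .
\]
So $\Delta_j\ge0$ on $I_j$, which proves the lemma.\qed

\end{document}
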